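# Full exceptional collections on odd symplectic Grassmannians and on all smooth Schubert varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a full exceptional collection on every odd symplectic Grassmannian $\mathrm{IGr}(k,2n+1)$, and a full rectangular Lefschetz collection on the horospherical ninefold of type $(B_3,\omega_2,\omega_3)$. We deduce that every smooth Schubert variety in a complex flag variety $G/P$ has a full exceptional collection.

## 1. Introduction

We work over $\mathbb C$ and write $D(X)$ for the bounded derived category of coherent sheaves. All functors are derived, and $\langle\ \rangle$ denotes the thick subcategory generated. In a semiorthogonal decomposition there are no morphisms from right to left.

Let $\widetilde V$ be a symplectic space of dimension $2n+2$, let $0\ne e\in\widetilde V$, and put $V=e^\perp$. The *odd symplectic Grassmannian* $\mathrm{IGr}(k,2n+1)=\mathrm{IGr}(k,V)$ parametrizes isotropic $k$-dimensional subspaces of $V$. Mihai [Mi] showed that it is a smooth Schubert variety in $\mathrm{IGr}(k,\widetilde V)$, and that it is not homogeneous for $2\le k\le n$. Fonarev [Fo] conjectured that it always has a full exceptional collection. See also [GPPS, Ca], where this is related to Dubrovin's conjecture.

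**Previous results.** Kuznetsov and Polishchuk [KP] constructed exceptional collections of maximal length on the even symplectic Grassmannians, and Guseva and Novikov [GN] proved that they are full. Samokhin and van der Kallen [SvdK] constructed full exceptional collections on every $G/P$.

To my knowledge, the only non-homogeneous odd symplectic Grassmannians previously settled are:

- $\mathrm{IGr}(2,2n+1)$, by Kuznetsov and Pech [Ku, Pe];
- $\mathrm{IGr}(3,7)$, by Fonarev [Fo];
- $\mathrm{IGr}(3,9)$, by Cattani [Ca].

Among the other non-homogeneous smooth horospherical varieties of Picard rank one, the known cases are $(B_3,\omega_1,\omega_3)$ and the $G_2$-variety; see [GPPS].

**New results.** Let $X=\mathrm{IGr}(k,V)$ and $r=n+1-k$. Let $U$ be the tautological bundle and put $S=U^\perp/U$, where the orthogonal is taken in $\widetilde V$. Thus $S$ is a symplectic bundle of rank $2r$. Write $\Sigma^a$ for Schur functors, and $S_\mu$ for the bundle associated with $S$ and the irreducible $\mathrm{Sp}_{2r}$-module of highest weight $\mu$. The notation $a\subset t\times w$ means that $a$ is a partition with at most $t$ rows and $a_1\le w$. For $0\le c\le k/2$, put
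$$
\mathcal A_c=\big\langle\,\Sigma^aU^*\otimes S_\mu\ :\ a\subset(k-2c)\times(2r+2c),\ \ \mu\subset r\times c\,\big\rangle .
$$

**Theorem A.** *For all $1\le k\le n+1$ there is a semiorthogonal decomposition*
$$
D(\mathrm{IGr}(k,2n+1))=\big\langle \mathcal A_{\lfloor k/2\rfloor}(-\lfloor k/2\rfloor),\ \dots,\ \mathcal A_1(-1),\ \mathcal A_0\big\rangle .
$$
*Each $\mathcal A_c$ is generated by an exceptional collection of length $\binom{2r+k}{k-2c}\binom{r+c}{c}$.*

Let $M\subset\mathbb P(V_{\omega_2}\oplus V_{\omega_3})$ be the closure of the $\mathrm{Spin}_7$-orbit of the sum of the highest weight vectors. It is a smooth Fano ninefold of index $5$ [GPPS], and a Schubert variety in $F_4/P_3$ [HK].

**Theorem B.** *There is an exceptional collection $\mathcal B$ of length four on $M$ such that $(\mathcal B,\mathcal B(1),\dots,\mathcal B(4))$ is a full exceptional collection.*

**Theorem C.** *Let $G$ be a complex semisimple group and $P$ a parabolic subgroup. Every smooth Schubert variety in $G/P$ has a full exceptional collection.*

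Theorem C extends the existence theorem of [SvdK], which is one of its inputs. Theorems A and B are what is needed in types $C$ and $F_4$. We do not claim that the collections are strong or consist of vector bundles.

**Method.** We use Mihai's idea of treating the odd varieties as members of the symplectic series, through their embedding in the next even case. We also use his Borel–Weil construction of Proctor's modules for the odd symplectic group. The bundles $S_\mu$ need not be exceptional on $X$, because $e$ defines a section of $S$. Performing Mihai's construction in families, with $e$ allowed to vanish, provides the right replacements.

The shape of the blocks and the counting argument in Lemma 1 are adapted from [KP]. Exterior powers of symplectic bundles were used to prove fullness in [GN, Ca]. Here they enter through a single two-variable relation.

## 2. Semiorthogonality

Put $m=n+1=k+r$. A variety of isotropic flags in $V$ is cut out, in the corresponding flag variety of $\widetilde V$, by the section of the dual of the largest tautological bundle defined by $e$. This bundle is generated by $\widetilde V$, and all nonzero vectors are conjugate. So the section is regular by Bertini's theorem. In particular, $\mathcal O_X$ has the Koszul resolution $\Lambda^\bullet U$ on $\mathrm{IGr}(k,\widetilde V)$.

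We use Bott's theorem in the following form, also in families. To the bundle $\Sigma^\alpha U^*\otimes S_\nu$ on $\mathrm{IGr}(k,2m)$ attach the sequence
$$
(\alpha_1+m,\ \dots,\ \alpha_k+r+1;\ \nu_1+r,\ \dots,\ \nu_r+1).\tag{1}
$$
The bundle is acyclic if an entry is zero or two entries have the same absolute value. Otherwise its cohomology is one irreducible representation. Its degree is the length of the signed permutation that makes (1) positive and decreasing. It is the trivial representation if the absolute values are $1,\dots,m$.

We also use two standard facts about tensor products.

- If $a,b$ are partitions and $\Sigma^\alpha U^*$ is a summand of $\Sigma^bU^*\otimes\Sigma^aU\otimes\Lambda^jU$, then $\alpha_i\le b_i$ for all $i$, $\alpha_k\ge-a_1-1$, and $|\alpha|=|b|-|a|-j$.
- Summands $S_\nu$ of $S_\mu\otimes S_{\mu'}$ have $\nu_1\le\mu_1+\mu'_1$. Summands of $\Lambda^jS$ have $\nu_1\le1$.

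**Lemma 1.** *If $c<d$, then $\operatorname{RHom}(\mathcal A_c(-c),\mathcal A_d(-d))=0$.*

*Proof.* Take a generator of each category and use the Koszul resolution. It suffices to show that $\Sigma^\alpha U^*\otimes S_\nu$ is acyclic on $\mathrm{IGr}(k,\widetilde V)$ when
$$
\alpha_i\le c-d\ \text{ for } i>k-2d,\qquad \alpha_k\ge-2r-c-d-1,\qquad \nu_1\le c+d .
$$
The last $2d+r$ entries of (1) then have absolute value at most $r+c+d<2d+r$. So one of them is zero, or two have the same absolute value. ∎

**Lemma 2.** *Let $a,b\subset k\times2r$ with $|a|\ge|b|$. Then $\operatorname{RHom}_X(\Sigma^aU^*,\Sigma^bU^*)$ is $\mathbb C$ if $a=b$, and zero otherwise.*

*Proof.* Let $\Sigma^\alpha U^*$ be a summand of $\Sigma^bU^*\otimes\Sigma^aU\otimes\Lambda^jU$. If $\alpha_k<0$, then $|\alpha_k+r+1|\le r$, so the summand is acyclic. If $\alpha_k\ge0$, then $|\alpha|\le0$ forces $\alpha=0$ and $j=0$. By Schur's lemma this summand occurs only when $a=b$, and then once. ∎

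## 3. An exceptional collection in each block

Fix $c$ and put $t=k-2c$.

### 3.1. Borel–Weil in families

Let $R=\mathbb C^{2r}$ be a symplectic space, and let $R_\nu$ denote the irreducible $\mathrm{Sp}(R)$-modules. On $X$ we have $e\in U^\perp$, so $e$ gives a section of $S$. The pair $(S,e)$ defines a morphism to the quotient stack,
$$
\varphi:X\to\mathfrak R=[R/\mathrm{Sp}(R)],\qquad \varphi^*(R_\nu\otimes\mathcal O)=S_\nu .
$$
Let $\mathcal L$ be the tautological bundle on the Lagrangian Grassmannian $\mathrm{LGr}(R)$. Define $P_\mu\in D(\mathfrak R)$ to be the direct image of $\Sigma^\mu\mathcal L^*$ under
$$
\{(v,\mathcal L):v\in\mathcal L\}\longrightarrow R .
$$
The fibre over $v\neq0$ is the maximal odd symplectic Grassmannian of $v^\perp$. So away from the origin $P_\mu$ is the family of Borel–Weil modules of [Mi, §6].

**Lemma 3.**

(a) *$P_\mu$ is an iterated extension of one copy of $R_\mu\otimes\mathcal O$ and shifts of objects $R_\nu\otimes\mathcal O$ with $\nu\subsetneq\mu$.*

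(b) *If $|\nu|\le|\mu|$, then $\operatorname{RHom}_{\mathfrak R}(R_\nu\otimes\mathcal O,P_\mu)$ is $\mathbb C$ for $\nu=\mu$, and zero otherwise.*

*Proof.* (a) The incidence variety has the Koszul resolution $\Lambda^\bullet\mathcal L$ in $R\times\mathrm{LGr}(R)$. The summands $\Sigma^\nu\mathcal L^*$ of $\Sigma^\mu\mathcal L^*\otimes\Lambda^j\mathcal L$ are obtained by lowering $j$ entries of $\mu$ by one. Such a summand is acyclic if $\nu_r=-1$. Otherwise its cohomology is $R_\nu$, in degree zero.

(b) The space in question is
$$
\operatorname{Hom}_{\mathrm{Sp}(R)}\big(R_\nu,\ H^\bullet(\mathrm{LGr}(R),\Sigma^\mu\mathcal L^*\otimes\operatorname{Sym}\mathcal L^*)\big).
$$
By Pieri's rule and Borel–Weil, it is $\mathbb C$ if $\nu/\mu$ is a horizontal strip, and zero otherwise. ∎

### 3.2. A flag correspondence

Let $X_t=\mathrm{IGr}(t,V)$, and let $F$ be the variety of isotropic flags $U_t\subset U\subset V$. Write $\pi:F\to X$ and $p:F\to X_t$ for the projections, and put $K=U/U_t$.

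Inside the relative Grassmannian $\mathrm{IGr}_{X_t}(2c,U_t^\perp/U_t)$, the variety $F$ is the zero scheme of a section of $K^*$. By §2 it has the expected codimension $k-t=2c$. The symplectic bundle $U_t^\perp/U_t$ has rank $2(r+2c)$.

**Lemma 4.** *Let $P\in\langle R_\nu\otimes\mathcal O:\nu_1\le2c\rangle\subset D(\mathfrak R)$.*

(a) *If $\gamma$ is a partition with $\gamma_1\le2r+2c$, then $p_*(\Sigma^\gamma K\otimes\pi^*\varphi^*P)\in\langle\mathcal O_{X_t}\rangle$.*

(b) *The natural map $R\Gamma(\mathfrak R,P)\otimes\mathcal O_{X_t}\to p_*\pi^*\varphi^*P$ is an isomorphism.*

*Proof.* We may assume $P=R_\nu\otimes\mathcal O$. Use the Koszul resolution $\Lambda^\bullet K$ of $\mathcal O_F$ and the relative Bott theorem.

(a) For any summand of $\Sigma^\gamma K\otimes\Lambda^jK\otimes S_\nu$, the sequence (1) has $r+2c$ entries. They are at most $r+2c$. They are at least $-(2r+2c+1)+(r+1)=-(r+2c)$. So the direct image of the summand is zero or a shift of $\mathcal O$.

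(b) For $\Lambda^jK\otimes S_\nu$, the first $2c$ entries of (1) form the set $\{r,\dots,r+2c\}\setminus\{r+j\}$. If $r=0$, only $j=0$ contributes and the claim follows.

Let $r>0$. The last $r$ entries lie in $[1,r+2c]$. They avoid the first $2c$ entries only if they are $r+j,r-1,\dots,1$, that is, only if $\nu=(j)$. In that case the direct image is $\mathcal O[-j]$. Thus $p_*S_\nu=\mathcal O$ if $\nu$ has at most one row, and $p_*S_\nu=0$ otherwise.

On the other side, $R\Gamma(\mathfrak R,P)=(R_\nu\otimes\operatorname{Sym}R^*)^{\mathrm{Sp}(R)}$. This is $\mathbb C$ if $\nu=(j)$ for some $j$, and zero otherwise. Its generator maps to the nonzero section $e^j$ of $\operatorname{Sym}^jS$. A nonzero endomorphism of $\mathcal O_{X_t}$ is an isomorphism. ∎

### 3.3. The exceptional objects

By Lemma 2 applied to $X_t$, the bundles $\Sigma^aU_t^*$ with $a\subset t\times(2r+2c)$, ordered by increasing $|a|$, form an exceptional collection. Let $D_b$ be the left mutation of $\Sigma^bU_t^*$ through all members with $|a|<|b|$. Then, for $|a|\le|b|$,
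$$
\operatorname{RHom}(\Sigma^aU_t^*,D_b)=\begin{cases}\mathbb C&a=b,\\0&a\neq b.\end{cases}\tag{2}
$$
For $b\subset t\times(2r+2c)$ and $\mu\subset r\times c$, put
$$
G_{b,\mu}=\Sigma^bU^*\otimes S_\mu,\qquad E_{b,\mu}=\pi_*p^*D_b\otimes\varphi^*P_\mu .
$$
Choose a total order on these pairs that refines the lexicographic order on $(|b|,|\mu|)$.

**Proposition 5.** *The objects $E_{b,\mu}$, in decreasing order, form an exceptional collection generating $\mathcal A_c$.*

*Proof.* By Borel–Weil, $\pi_*\Sigma^aU_t^*=\Sigma^aU^*$. Together with Lemma 3(a), this shows that $E_{b,\mu}$ is an iterated extension of one copy of $G_{b,\mu}$ and shifts of objects $G_{a,\nu}$ with $(a,\nu)<(b,\mu)$. So the $E_{b,\mu}$ generate $\mathcal A_c$. It remains to prove that
$$
\operatorname{RHom}(G_{a,\nu},E_{b,\mu})=\begin{cases}\mathbb C&(a,\nu)=(b,\mu),\\0&(a,\nu)<(b,\mu).\end{cases}
$$

Put $P=R_\nu^*\otimes P_\mu$. It satisfies the hypothesis of Lemma 4, and the left side equals
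$$
R\Gamma\big(X_t,\ D_b\otimes p_*(\Sigma^aU\otimes\pi^*\varphi^*P)\big).
$$
On $F$, the bundle $\Sigma^aU$ has a filtration with factors $\Sigma^{a'}U_t\otimes\Sigma^\gamma K$, where $a',\gamma\subset a$ and $|a'|+|\gamma|=|a|$. The only factor with $\gamma=\varnothing$ is one copy of $\Sigma^aU_t$.

We have $|a|\le|b|$. By Lemma 4(a) and (2), a factor contributes nothing unless $a'=b$, which forces $a=b$ and $\gamma=\varnothing$. By Lemma 4(b), that factor contributes $R\Gamma(\mathfrak R,P)$. When $a=b$ we have $|\nu|\le|\mu|$, so Lemma 3(b) finishes the proof. ∎

## 4. Fullness

Let $\mathcal T\subset D(X)$ be generated by all the $\mathcal A_c(-c)$. By Lemma 1 and Proposition 5, it is generated by an exceptional collection. So it equals $D(X)$ as soon as it contains every $\mathcal O(j)$.

Let $f:\mathrm{Fl}\to X$ be the bundle of full flags $U_1\subset\dots\subset U_k=U$, and put $L_i=(U_i/U_{i-1})^*$. For $x\in\mathbb Z^k$, define
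$$
L(x)=\bigotimes_iL_i^{\,x_i-(k-i)},\qquad T(x)=f_*L(x).
$$
By Bott's theorem, $T(x)=0$ if $x$ has a repeated entry. Otherwise $T(x)$ is a shift of $\Sigma^\lambda U^*$, where $(\lambda_i+k-i)_i$ is the decreasing rearrangement of $x$.

Let $C_c=(c-1,c-2,\dots,-c)$, a sequence of length $2c$, and put
$$
\mathcal J_c=\big\langle\,T(z,C_c)\otimes S_\mu\ :\ z\in\mathbb Z^{k-2c},\ \mu_1\le c\,\big\rangle ,
$$
with $\mathcal J_c=0$ if $2c>k$. We prove $\mathcal J_c\subset\mathcal T$ by descending induction on $c$. Since $\mathcal J_0$ contains every $\mathcal O(j)$, this will prove Theorem A.

Assume $\mathcal J_{c+1}\subset\mathcal T$, and fix $\mu$ with $\mu_1\le c$. Put $t=k-2c$ and $u=2n+1-k+c$. Call $z\in\mathbb Z^t$ *good* if $T(z,C_c)\otimes S_\mu\in\mathcal T$, and *bad* otherwise. This does not depend on the order of the entries of $z$.

**Lemma 6.**

(i) *A tuple is good if it has a repeated entry, or has an entry in $[-c,c-1]$, or has all its entries in $[0,u]$.*

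(ii) *If $(j,z')$ is good for $2n+1$ consecutive integers $j$, then it is good for all $j$.*

(iii) *Let $t\ge2$, $a\ge0$, $b\ge1$ and $z'\in\mathbb Z^{t-2}$. Suppose that $(a',-b',z')$ is good for all $a'\ge0$ and $b'\ge1$ such that $a'<a$ or $b'<b$. Then $(a,-b,z')$ is good.*

*Proof.* (i) In the first two cases $T(z,C_c)=0$. If the entries are distinct and lie in $[c,u]$, then $T(z,C_c)\otimes S_\mu$ is a shift of a generator of $\mathcal A_c(-c)$.

(ii) Use the exact Koszul complex with terms $\Lambda^jV^*\otimes L_1^{-j}$, for $0\le j\le 2n+1$.

(iii) Put $S'=U_2^\perp/U_2$, $x=(0,-1,z',C_c)$ and $i=a+b-1$. We compute
$$
\Theta=f_*\big(\Lambda^iS'\otimes L(x)\big)
$$
in two ways.

First, $S'$ has a filtration with factors $S$ and $L_j^{\pm1}$ for $3\le j\le k$. So $\Theta$ is an iterated extension of objects $T(x+\varepsilon)\otimes\Lambda^gS$, where $\varepsilon\in\{-1,0,1\}^k$ and $\varepsilon_1=\varepsilon_2=0$.

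Suppose $x+\varepsilon$ has distinct entries. The values $0$ and $-1$ are taken by its first two entries. So the entry $0$ of $C_c$ must move to $1$, then the entry $1$ must move to $2$, and so on up to $c-1\mapsto c$. Likewise the entries $-1,\dots,-c$ of $C_c$ must move to $-2,\dots,-c-1$. Thus $x+\varepsilon$ contains all entries of $C_{c+1}$. This also holds for $c=0$. Hence
$$
\Theta\otimes S_\mu\in\mathcal J_{c+1}\subset\mathcal T .
$$

Second, $S'$ is the cohomology of the monad $U_2\to\widetilde V\otimes\mathcal O\to U_2^*$. So $\Lambda^iS'$ is quasi-isomorphic to a complex made of the terms
$$
\operatorname{Sym}^\alpha U_2\otimes\Lambda^j\widetilde V\otimes\operatorname{Sym}^\beta U_2^*,\qquad\alpha+j+\beta=i.
$$
By Clebsch–Gordan,
$$
\operatorname{Sym}^\alpha U_2\otimes\operatorname{Sym}^\beta U_2^*=\bigoplus_{l=0}^{\min(\alpha,\beta)}\Sigma^{(\beta-l,\;l-\alpha)}U_2^* .
$$
The exponents of $L_1$ and $L_2$ in $L(x)$ are equal, so
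$$
f_*\big(\Sigma^{(\beta-l,\;l-\alpha)}U_2^*\otimes L(x)\big)=T(\beta-l,\ l-\alpha-1,\ z',C_c).
$$
Therefore $\Theta$ is an iterated extension of shifts of objects $T(a',-b',z',C_c)$ with $a'\ge0$, $b'\ge1$ and $a'+b'\le a+b$. The pair $(a,b)$ occurs exactly once, with $j=l=0$. Every other pair has $a'<a$ or $b'<b$. The claim follows. ∎

**Lemma 7.** *Every tuple is good.*

*Proof.* Suppose a bad tuple exists. We construct $p_1,\dots,p_t\in[0,u]$ such that $p_s$ is the least nonnegative integer for which some bad tuple begins with $(p_1,\dots,p_s)$. At the same time we prove, for $0\le s<t$:

$(*_s)$ No bad tuple begins with $(p_1,\dots,p_s,-b)$, where $1\le b\le c+s$.

Statement $(*_0)$ follows from (i). Suppose $1\le s<t$, that $p_1,\dots,p_s$ have been constructed, and that $(*_{s-1})$ holds. Let $1\le b\le c+s$, and let $z'\in\mathbb Z^{t-2}$ begin with $(p_1,\dots,p_{s-1})$. The tuple $(a',-b',z')$ is good for $0\le a'<p_s$, by minimality of $p_s$. It is good for $1\le b'<b$, by $(*_{s-1})$. So $(p_s,-b,z')$ is good by (iii), which proves $(*_s)$.

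Now suppose $0\le s<t$ and $(*_s)$ holds. We construct $p_{s+1}$. Some bad tuple begins with $(p_1,\dots,p_s)$. The interval $[-c-t+1,u]$ contains exactly $2n+1$ integers. Applying (ii) to one entry at a time, we may assume that the remaining $t-s$ entries lie in this interval. They are distinct by (i), and none lies in $[-c-s,-1]$ by $(*_s)$. The interval contains only $t-s-1$ other negative integers. So one of these entries lies in $[0,u]$. Hence $p_{s+1}$ exists and is at most $u$.

We obtain a bad tuple $(p_1,\dots,p_t)$ with all entries in $[0,u]$, contradicting (i). ∎

This completes the induction and the proof of Theorem A.

## 5. The ninefold $M$

### 5.1. Geometry

The notation of §§2–4 is no longer in force. Let $Z=\mathrm{OGr}(2,7)$ and $Y=\mathrm{OGr}(3,7)$, with tautological bundles $U$ and $U_3$. The variety $Y$ is the six-dimensional quadric in $\mathbb P(\Delta)$, where $\Delta$ is the spin representation. Let $h$ be the hyperplane class of $Z$, and let $N^*\subset\Delta\otimes\mathcal O_Z$ be the rank two spinor bundle. Then
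$$
\det N=\det U^*=\mathcal O(h),\qquad U^\perp/U\cong\operatorname{Sym}^2N(-h),\qquad\omega_Z=\mathcal O(-4h).
$$

We recall the geometry of $M$ from [GPPS, §§1.5–1.6], where the letters $Y$ and $Z$ are interchanged. The closed orbits in $M$ are $Y$ and $Z$, of codimensions $3$ and $2$. The open set $M\setminus Y$ is the total space of $N$. The blow-up $\sigma:M'\to M$ of $Y$ is the $\mathbb P^2$-bundle
$$
q:M'=\mathrm{Gr}_Z(2,N^*\oplus\mathcal O)\to Z .
$$
Its exceptional divisor $E$ consists of the planes containing $\mathcal O$, and is the variety of flags $U\subset U_3$. We have $\omega_M=\mathcal O(-5)$, so $\det N_{Y/M}=\mathcal O_Y(-1)$.

In these terms $\sigma$ is the natural map to $\mathrm{Gr}(2,\Delta\oplus\mathbb C)\subset\mathbb P(\Lambda^2\Delta\oplus\Delta)$. Let $\mathcal N$ be the restriction to $M$ of the dual tautological bundle, and write $\det\mathcal N=\mathcal O(1)=\mathcal O(H)$. The summand $\mathbb C$ gives a regular section of $\mathcal N$ vanishing on $Z$. Omitting pullbacks, we have $H=h+E$ and exact sequences
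$$
0\to\mathcal O(-E)\to N\oplus\mathcal O\to\mathcal N\to0\quad\text{on }M',\tag{3}
$$
$$
0\to\mathcal O_E(H+E)\to U_3^*\to U^*|_E\to0\quad\text{on }E.\tag{4}
$$
The sheaves $\mathcal O_E(E)$ and $\mathcal O_E(2E)$, tensored with any pullback from $Y$, are killed by $\sigma_*$.

Put $Q=\sigma_*q^*U^*$. We describe $\sigma^*Q$ by a modification along $E$, in the spirit of [GPPS, §7]. Let $\widetilde Q$ be the fibre product of the sheaves $U^*$ and $U_3^*$ over $U^*|_E$, so that
$$
0\to\mathcal O_E(H+E)\to\widetilde Q\to U^*\to0.\tag{5}
$$
The derived restriction of $\widetilde Q$ to $E$ has cohomology sheaves
$$
\mathcal H^0=U_3^*,\qquad\mathcal H^{-1}=\mathcal O_E(H+E)\otimes\mathcal O(-E)=\mathcal O_E(H).\tag{6}
$$
Both are pulled back from $Y$. By Orlov's blow-up decomposition [Or], $\widetilde Q\in\sigma^*D(M)$. Applying $\sigma_*$ to (5) gives $\widetilde Q=\sigma^*Q$.

Write $\mathcal N^{a,b}=\Sigma^{(a,b)}\mathcal N$ and $N^{a,b}=\Sigma^{(a,b)}N$. We prove Theorem B for
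$$
\mathcal B=(Q,\ \mathcal N^{1,-1},\ \mathcal N^{1,0},\ \mathcal N^{1,1}).
$$

### 5.2. Exceptionality

Let $b<0$. By the relative Bott theorem and the branching rule, $q_*\mathcal N^{a,b}=0$ if $b=-1$ or $a=-2$. Otherwise it is a shift of $\bigoplus N^{a',b'}$, where the sum is over
$$
\begin{aligned}
a\ge a'\ge-1\ge b'\ge b+1&\qquad\text{if }a\ge-1,\\
-2\ge a'\ge a+1\ge b'\ge b+1&\qquad\text{if }a\le-3.
\end{aligned}\tag{7}
$$
On $Z$, the highest weights of $N^{a',b'}$ and $U^*\otimes N^{a',b'}$, shifted by $\rho=\frac12(5,3,1)$, are respectively
$$
\tfrac12(a'+b'+5,\ a'+b'+3,\ a'-b'+1),\qquad\tfrac12(a'+b'+7,\ a'+b'+3,\ a'-b'+1).
$$
By Bott's theorem:

- $N^{a',b'}$ is acyclic if $b'\in\{-1,-2\}$ or $a'+b'\in\{-3,-4\}$;
- $U^*\otimes N^{a',b'}$ is acyclic if $b'\in\{-1,-3\}$, or $a'\in\{-2,-4\}$, or $a'+b'\in\{-3,-7\}$.

We must show that $\mathcal B$ is exceptional and that $\operatorname{RHom}(\mathcal B(t),\mathcal B)=0$ for $1\le t\le4$. Serre duality exchanges $t$ with $5-t$ and the source with the target. So three checks suffice.

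*Between the three bundles, for $t=0,1,2$.* By (7), $\mathcal N^{a,b}$ is acyclic if $a\ge-2$ and $-3\le b\le-1$. It is also acyclic if $-2\le a\le0$ and $b=-4$. The summands $\mathcal N^{a,b}$ of $(\mathcal N^{1,\beta})^*\otimes\mathcal N^{1,\beta'}$ satisfy $-2\le b\le0\le a\le2$ and $a+b=\beta'-\beta$. So their twists by $\mathcal O(-1)$ and $\mathcal O(-2)$ are acyclic. If $\beta'\le\beta$, they are themselves acyclic, except for one copy of $\mathcal O$ when $\beta=\beta'$.

*From the bundles to $Q$, for $0\le t\le4$.* We need $U^*\otimes q_*\mathcal N^{a,b}$ to be acyclic for $-5\le b\le-1$ and $b\le a\le b+2$. Every pair $(a',b')$ arising in (7) has $b'\in\{-1,-3\}$, or has $a'\in\{-2,-4\}$, or equals $(-1,-2)$ or $(-3,-4)$. All of these are covered above.

*From $Q$ to $Q$, for $t=0,1,2$.* By (5), $\operatorname{RHom}(Q(t),Q)=\operatorname{RHom}(\widetilde Q(tH),U^*)$ is an extension of
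$$
R\Gamma\big(M',U\otimes U^*(-tH)\big)\quad\text{and}\quad R\Gamma\big(E,U^*(-(t+1)H)\big)[-1].
$$
The first is $\mathbb C$ for $t=0$. It vanishes for $t=1,2$, since $H$ has degree one on the fibres of $q$. The second vanishes because the $\rho$-shifted weights $(3,1,0)$, $\frac12(5,1,-1)$ and $(2,0,-1)$ are singular.

So $(\mathcal B,\dots,\mathcal B(4))$ is exceptional. Let $\mathcal T$ be the category it generates. Its generators are $Q,\dots,Q(4)$ and the $\mathcal N^{a,b}$ with $1\le a\le5$ and $a-2\le b\le a$.

### 5.3. A criterion for fullness

Let $\mathbb C^*$ act on $M$ by scaling the summand $\mathbb C$. The fixed locus is $Y\sqcup Z$. Normalize the action so that $N_{Y/M}$ has weight $1$ and $N_{Z/M}$ has weight $-1$.

For a nonzero equivariant object $A$, let $y(A)$ and $z(A)$ be the highest weights of the derived restrictions $A|_Y$ and $A|_Z$, with value $-\infty$ if the restriction vanishes. At least one is finite, since the support of $A$ contains a fixed point. Let $A_Y\in D(Y)$ and $A_Z\in D(Z)$ be the components of these weights, and put $\ell(A)=y(A)-z(A)$.

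**Lemma 8.** *Suppose that, as $A$ ranges over the equivariant objects lying in $\mathcal T$, the $A_Z$ with $\ell(A)\le2$ generate $D(Z)$, and the $A_Y$ with $\ell(A)\ge3$ generate $D(Y)$. Then $\mathcal T=D(M)$.*

*Proof.* We use weight estimates of the kind in [Te, HL]. If $\mathcal T\neq D(M)$, then some $\mathcal O(j)$ is not in $\mathcal T$. Mutating it equivariantly through the collection gives a nonzero equivariant $F\in\mathcal T^\perp$. Let $f_Y,f_Z$ be the lowest weights of $F|_Y,F|_Z$, with value $+\infty$ for a zero restriction. Let $F^Y,F^Z$ be the corresponding components.

For equivariant $A\in\mathcal T$ we have $R\Gamma(M,A^\vee\otimes F)=0$. Hence
$$
R\Gamma(M\setminus Y,A^\vee\otimes F)\cong R\Gamma_Y(M,A^\vee\otimes F)[1].\tag{8}
$$
Filter the left side by powers of the ideal of $Z$. The filtration is finite in each weight, with factors
$$
R\Gamma\big(Z,(A^\vee\otimes F)|_Z\otimes\operatorname{Sym}^iN_{Z/M}^*\big).
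$$
So the weights of the left side are at least $f_Z-z(A)$, and the component of that weight is $\operatorname{RHom}(A_Z,F^Z)$.

The local cohomology has a filtration with factors
$$
R\Gamma\big(Y,(A^\vee\otimes F)|_Y\otimes\det N_{Y/M}\otimes\operatorname{Sym}^iN_{Y/M}\big)[-3].
$$
So the weights of the right side are at least $f_Y+3-y(A)$, and the component of that weight is a shift of $\operatorname{RHom}(A_Y,F^Y(-1))$.

Put $d=f_Y+3-f_Z$. If $d\ge3$, then $F^Z\ne0$, but (8) gives $\operatorname{RHom}(A_Z,F^Z)=0$ whenever $\ell(A)\le2$. If $d\le2$, then $F^Y\ne0$, but (8) gives $\operatorname{RHom}(A_Y,F^Y(-1))=0$ whenever $\ell(A)\ge3$. Either case contradicts the hypothesis. ∎

### 5.4. Verification of the criterion

We first show that $\mathcal O_Y\in\mathcal T$. On $M'$, the bundle $\mathbb C^7\otimes\mathcal O(H+E)=\mathbb C^7\otimes\mathcal O(h+2E)$ has a filtration with factors
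$$
U^*(2E),\qquad\operatorname{Sym}^2N(2E),\qquad U^*(H+E).
$$
We have $\sigma_*\mathcal O(H+E)=\mathcal O(1)$. By (4), $\sigma_*(U^*(E)|_E)=0$, so $\sigma_*U^*(E)=Q$ and $\sigma_*U^*(H+E)=Q(1)$.

By (3), the cokernel of the injection $\operatorname{Sym}^2N\to\operatorname{Sym}^2\mathcal N$ has a filtration with factors $N|_E$ and $\mathcal O_E$. Moreover $N|_E$ has factors $\mathcal O_E(-E)$ and $\mathcal O_E(H)$. After twisting by $2E$, all of these are killed by $\sigma_*$. Thus $\sigma_*\operatorname{Sym}^2N(2E)=\mathcal N^{2,0}$.

It follows that $\sigma_*U^*(2E)\in\mathcal T$, and therefore $\sigma_*(U^*(2E)|_E)\in\mathcal T$. By (4) and relative duality, the last object is
$$
\sigma_*\mathcal O_E(H+3E)[1]=\mathcal O_Y(1)\otimes\det N_{Y/M}[-1]=\mathcal O_Y[-1].
$$

Next, the Koszul complex of $Z$ shows that $\mathcal N^{a,b}\otimes\mathcal O_Z\in\mathcal T$ for $2\le a\le5$ and $b\in\{a-1,a\}$.

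With the natural linearizations, $\mathcal N|_Z=N$ and $Q|_Z=U^*$ have weight $0$. The restriction $\mathcal N|_Y$ is $\mathcal O_Y(1)$ in weight $0$ plus $\mathcal O_Y$ in weight $1$. By (6), $Q|_Y$ is $U_3^*$ in weight $0$ plus $\mathcal O_Y(1)[1]$ in weight $-1$. This gives the following table.

| $A$ | $\ell(A)$ | $A_Z$ | $A_Y$ |
|---|---|---|---|
| $\mathcal N^{a,b}$ | $a$ | $N^{a,b}$ | $\mathcal O(b)$ |
| $Q(t)$ | $t$ | $U^*(t)$ | $U_3^*(t)$ |
| $\mathcal N^{a,b}\otimes\mathcal O_Z$ | $-\infty$ | $N^{a-1,b-1}[2]$ | $0$ |
| $\mathcal O_Y$ | $+\infty$ | $0$ | $\mathcal O$ |

*On $Z$.* The objects with $\ell\le2$ give
$$
\mathcal O(1),\dots,\mathcal O(4),\qquad N,\dots,N(3),\qquad U^*,U^*(1),U^*(2),\qquad N^{1,-1}=U^\perp/U .
$$
Their span also contains $\mathbb C^7/U$, an extension of $U^*$ by $U^\perp/U$. By [Ku, §7], the collection
$$
\big(\mathcal O,U^*,N,\ \dots,\ \mathcal O(3),U^*(3),N(3)\big)
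$$
is full and exceptional on $Z$. The bundles $U^*$ and $N$ are mutually orthogonal, because $U\otimes N\cong U^*\otimes N^{0,-1}$ is acyclic. Exchange the last two objects, and move $U^*(3)$ to the front, where it becomes $U^*(-1)=U$. Mutate $(U,\mathcal O)$ to $(\mathcal O,\mathbb C^7/U)$. Then move $\mathcal O$ to the end, where it becomes $\mathcal O(4)$. The resulting full collection lies in our span.

*On $Y$.* The objects with $\ell\ge3$ give $\mathcal O,\dots,\mathcal O(5)$, $U_3^*(3)$ and $U_3^*(4)$. Identify $Y$ with a component of $\mathrm{OGr}(4,8)$, whose tautological bundle $U_4$ satisfies $U_4/U_3\cong\mathcal O$. The two spinor bundles of the quadric $Y$ are $\mathcal S'=U_4$ and $\mathcal S''=U_4^*(-1)$. The sequence $0\to U_4\to\mathcal O^8\to U_4^*\to0$ shows that our span contains Kapranov's full collection [Ka]
$$
\big(\mathcal O,\dots,\mathcal O(3),\ \mathcal S'(4),\mathcal S''(4),\ \mathcal O(4),\mathcal O(5)\big).
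$$

Lemma 8 now proves Theorem B. ∎

## 6. Smooth Schubert varieties

**Lemma 9.** *Let $f:X\to B$ be a Zariski-locally trivial fibration of smooth connected projective varieties, with fibre $F$. If $B$ and $F$ have full exceptional collections, then so does $X$.*

*Proof.* By [Sa, Theorem 3.1], if objects $\mathcal E_1,\dots,\mathcal E_s\in D(X)$ restrict to a full exceptional collection on every fibre, then $D(X)$ has a semiorthogonal decomposition into the copies $f^*D(B)\otimes\mathcal E_i$ of $D(B)$. We construct such objects.

Let $E$ be exceptional on $F$, and let $P$ be a perfect complex on $F\times T$ whose restriction over a point $t\in T$ is isomorphic to $E$. By base change and Nakayama's lemma, $L=\mathrm{pr}_{T*}R\mathcal Hom(E\boxtimes\mathcal O,P)$ is a line bundle near $t$, and the evaluation $E\boxtimes L\to P$ is an isomorphism over a neighbourhood of $t$. Taking $T=\operatorname{Aut}^0(F)$ shows that the stabilizer of the isomorphism class of $E$ is open. So it is all of $\operatorname{Aut}^0(F)$.

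Choose a finite trivializing cover of $B$ by nonempty open sets $B_j$. They have a common point, and we may assume that the trivializations agree there. The transition maps then take values in $\operatorname{Aut}^0(F)$. Hence $E$ determines an isomorphism class of objects on every fibre.

Suppose an object with these restrictions has been constructed over $B_1\cup\dots\cup B_{j-1}$. Over the overlap with $B_j$ it has the form $E\boxtimes L$. The line bundle $L$ extends to $B_j$, which is smooth. Gluing the two complexes along this isomorphism extends the object over $B_j$. Applying this to each member of a full exceptional collection on $F$ gives the $\mathcal E_i$. ∎

*Proof of Theorem C.* By Richmond and Slofstra [RS, Corollary 3.7], a smooth Schubert variety in $G/P$ is an iterated Zariski-locally trivial fibration whose fibres are smooth Schubert varieties in flag varieties of Picard rank one. By Hong–Mok [HM, Proposition 3.7] and Hong–Kwon [HK, Theorem 1.3], each such fibre is one of the following (see also [RS, Theorem 3.8]):

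- a rational homogeneous variety, possibly a linear space;
- an odd symplectic Grassmannian;
- the ninefold $M$.

These have full exceptional collections by [SvdK], Theorem A and Theorem B, respectively. Apply Lemma 9 repeatedly. ∎

## References

- [Ca] W. Cattani, *On the derived category of IGr(3,9)*, arXiv:2305.06867.
- [Fo] A. Fonarev, *On the bounded derived category of IGr(3,7)*, arXiv:1804.06946.
- [GN] L. Guseva, A. Novikov, *Full exceptional collections on the isotropic Grassmannians*, arXiv:2505.13005.
- [GPPS] R. Gonzales, C. Pech, N. Perrin, A. Samokhin, *Geometry of horospherical varieties of Picard rank one*, IMRN (2022), arXiv:1803.05063.
- [HK] J. Hong, M. Kwon, *Rigidity of smooth Schubert varieties in a rational homogeneous manifold associated to a short root*, arXiv:1907.09694.
- [HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
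- [HM] J. Hong, N. Mok, *Characterization of smooth Schubert varieties in rational homogeneous manifolds of Picard number 1*, J. Algebraic Geom. 22 (2013).
- [Ka] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988).
- [KP] A. Kuznetsov, A. Polishchuk, *Exceptional collections on isotropic Grassmannians*, arXiv:1110.5607.
- [Ku] A. Kuznetsov, *Exceptional collections for Grassmannians of isotropic lines*, Proc. London Math. Soc. 97 (2008).
- [Mi] I. A. Mihai, *Odd symplectic flag manifolds*, Transform. Groups 12 (2007).
- [Or] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
- [Pe] C. Pech, *Quantum cohomology of the odd symplectic Grassmannian of lines*, J. Algebra 375 (2013).
- [RS] E. Richmond, W. Slofstra, *Billey–Postnikov decompositions and the fibre bundle structure of Schubert varieties*, arXiv:1408.0084.
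- [Sa] A. Samokhin, *Some remarks on the derived categories of coherent sheaves on homogeneous spaces*, J. London Math. Soc. 76 (2007).
- [SvdK] A. Samokhin, W. van der Kallen, *Highest weight category structures on rep(B) and full exceptional collections on generalized flag varieties over ℤ*, arXiv:2407.13653.
- [Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).
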